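\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=teal,linkcolor=teal]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{STEIN DOMAINS WITH EXOTIC BELT SPHERES.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a Floer group to certain two-component Legendrian links, using the factor of $\F_2[\Z/3]$ cut out by a non-trivial idempotent, and show that it is the same in every Liouville filling with $c_1=0$. As an application, for each $n\geq 4$ and $k\in\{2,3\}$ we construct a closed contact $(2n-1)$-manifold which has no Liouville filling, but which one subcritical surgery of index $k$ turns into the boundary of a subcritical Stein domain. Hence Eliashberg's splitting theorem for fillings does not extend to subcritical surgeries in any dimension at least seven. This answers a question of Ghiggini, Niederkr\"uger and Wendl in the negative.
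\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the \textit{positive Floer group} $HF_+(D_1,D_2;b)$ of two Lagrangian discs in a Liouville domain $W$, twisted by a class $b\in H^2(W;\Z)$ (see Section~\ref{s:def}). Its coefficient field is the factor $\F_4$ of $\F_2[\Z/3]=\F_2\times\F_4$, and it vanishes if the discs are disjoint. The definition involves $W$ and the discs. For the links considered here, the group depends only on data at the boundary.

Let $N$ be a compact connected $n$-manifold with boundary. We write $W(N)$ for its cotangent bundle, regarded as a Weinstein domain, and $Y(N)$ for the contact boundary. The outward conormal of a closed ball $\beta\subset\Int N$ is a Legendrian sphere $K(\beta)\subset Y(N)$. Given two balls $\beta_1,\beta_2$ with transverse boundaries, put
\[
U=\beta_1\cap\beta_2,\qquad \p_iU=U\cap\p\beta_i .
\]
A loop $\ell\subset U$ bounds a disc in each ball, and the two discs form a sphere $\sigma_\ell$. Fix a primitive cube root of unity $\zeta\in\F_4$. A class $b\in H^2(N;\Z)$ then defines a rank one local system $\cL_b$ on $U$, with holonomy $\zeta^{b(\sigma_\ell)}$ along $\ell$. Our first result is the following:

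\begin{theorem}\label{t:invariance}
Let $n\geq4$, let $N$ be built from handles of index at most $2$, so that $H^2(Y(N))=H^2(N)$, and assume that $U$ is connected. Let $W$ be any Liouville filling of $Y(N)$ with $c_1(W)=0$, let $b\in H^2(W;\Z)$, and let $D_1,D_2\subset W$ be any Lagrangian discs with $\p D_i=K(\beta_i)$. Then, as ungraded vector spaces,
\[
HF_+(D_1,D_2;b)\cong H_*(U,\p_2U;\cL_b).
\]
\end{theorem}

We apply this to fillings of manifolds obtained by subcritical surgery. Y.~Eliashberg \cite{Eli,CE} proved that if a contact $3$-manifold $M'$ arises from $M$ by a surgery of index one, then every filling of $M'$ arises from a filling of $M$ by attaching a $1$-handle. P.~Ghiggini, K.~Niederkr\"uger and C.~Wendl \cite[Question 1.1]{GNW} asked whether the same holds for subcritical surgeries in higher dimensions: does every exact or Stein filling of $M'$ come from a filling of $M$ by attaching the handle? They showed that the belt sphere is null-homologous in every semipositive filling. J.~Bowden, D.~Crowley and A.~Stipsicz \cite{BCS} found Stein fillable smooth connected sums whose summands are not Stein fillable, but these examples do not answer the question, as is explained in \cite{GNW}. Further evidence for a positive answer came from the uniqueness theorems for fillings of subcritically fillable manifolds \cite{BGZ} and from the homological constraints in \cite{BGMZ}. We show that the answer is no.

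\begin{theorem}\label{t:main}
For any $n\geq4$ and $k\in\{2,3\}$, there are closed contact manifolds $M$ and $M'$ of dimension $2n-1$ such that:
\begin{itemize}
\item $M'$ is obtained from $M$ by one contact surgery of index $k$,
\item $M'$ is the boundary of a subcritical Stein domain,
\item $M$ is tight and has no Liouville filling.
\end{itemize}
In particular, no filling of $M'$ is obtained by attaching a handle to a Liouville filling of $M$.
\end{theorem}

\begin{remark}
Theorem~\ref{t:main} refutes the general statement in every dimension at least seven. It does not decide the special cases of dimension five, of connected sums ($k=1$), or of a prescribed index $k\geq4$.
\end{remark}

\begin{remark}
Our argument has parallels with that of M.~Zhao \cite{Zhao}, who built on M.~McLean \cite{McL} and O.~Lazarev \cite{Laz}. Zhao extracts an invariant from the idempotents of a Floer-theoretic ring, discards the part due to the constants, and shows that the rest does not depend on the filling. The examples there are analyzed in a finite cover and completed by a subcritical $2$-handle. Similar steps appear here for Lagrangian discs, with two differences. Independence of the filling is proved by producing an idempotent endomorphism of a Lagrangian sphere, in place of neck-stretching. And the subcritical handle, which preserves Zhao's invariant, erases ours.

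The use of cocore discs to obstruct fillings of $(+1)$-surgeries goes back to \cite{CET} in dimension three; see \cite{ALZ} for higher dimensions. Twisted coefficients were used in a related way in \cite{Rit,MS,Sie}. Discs whose Floer complex is a prescribed cellular complex appear in \cite{LS}. Proposition~\ref{p:rigid} is modeled on the known arguments for Lagrangians in cotangent bundles \cite{FSS}.
\end{remark}

\subsection{Sketch of the proof}
Call a manifold \textit{elementary} if it is a boundary connected sum of copies of $S^1\times D^{n-1}$ and $S^2\times D^{n-2}$. Theorem~\ref{t:main} rests on Theorem~\ref{t:invariance} and on the following statement, proved in Section~\ref{s:handle}.

\begin{theorem}\label{t:technical}
For $n\geq4$ and $k\in\{2,3\}$ there are an elementary $n$-manifold $N$, balls $\beta_1,\beta_2\subset\Int N$ with transverse boundaries and connected intersection $U$, and a manifold $N'$ obtained from $N$ by attaching one $k$-handle, such that:
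\begin{enumerate}
\item in $Y(N')$, the link $K(\beta_1)\cup K(\beta_2)$ is Legendrian isotopic to a pair of cosphere fibers;
\item $\beta_1\cup\beta_2$ lifts to an elementary cover $\wt N\to N$ of degree at most two;
\item $H_*(U,\p_2U;\cL_b)\neq0$ for some $b\in H^2(\wt N;\Z)$.
\end{enumerate}
\end{theorem}

The balls intersect in a thickened trefoil exterior. Modulo $2$, the Alexander polynomial of the trefoil is the idempotent $e=1+t+t^2$ of $\F_2[\Z/3]$. It is invertible in the factor where $t=1$ and zero in the other factor. The handle kills the sphere that carries the variable $t$, so only the first factor survives the surgery.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We use the standard facts (W1)--(W4) and Lemma~\ref{l:filling} from Section~\ref{s:background}. Let $M$ be the result of contact $(+1)$-surgery along $K(\beta_1)\cup K(\beta_2)\subset Y(N)$. By (W2), $W(N')$ is obtained from $W(N)$ by attaching a Weinstein $k$-handle away from this link. So the handle defines a surgery of index $k$ on $M$. Its result $M'$ is the $(+1)$-surgery along the same link in $Y(N')$. By (1) and (W3),
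\[
M'\cong Y\bigl(N'\setminus\{\text{two open balls}\}\bigr).
\]
This is the boundary of a subcritical Weinstein domain, and hence of a subcritical Stein domain \cite{CE}. Subcritical surgery preserves overtwistedness \cite{CMP}, and Stein fillable manifolds are tight \cite{Nie,BEM}. So $M$ is tight.

Suppose that $M$ has a Liouville filling. Undoing the two $(+1)$-surgeries by Weinstein $n$-handles gives a Liouville filling $W$ of $Y(N)$. The cocores are disjoint Lagrangian discs bounded by $K(\beta_1)$ and $K(\beta_2)$. By Lemma~\ref{l:filling}, the cover $Y(\wt N)\to Y(N)$ extends to a cover $\wt W\to W$. By the same lemma applied to $\wt W$, we have $c_1(\wt W)=0$, and the class $b$ of (3) extends over $\wt W$. The cocores lift to disjoint discs $D_1,D_2\subset\wt W$ bounded by the conormals of the lifted balls. Therefore $HF_+(D_1,D_2;b)=0$. By Theorem~\ref{t:invariance}, this contradicts (3).
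\end{proof}

\section{Background}\label{s:background}

\subsection{Conventions and notation}
Throughout, $n\geq4$. Liouville domains are connected and have dimension $2n$. A Lagrangian with boundary is properly embedded and has Legendrian boundary, which may move during an isotopy. A ball comes with an embedding of $D^n$, and this parametrizes its conormal.

In the ring $\F_2[\Z/3]=\F_2[t]/(t^3-1)$, the element $e=1+t+t^2$ is idempotent. The factor cut out by $e$ is $\F_2$, where $t=1$. The factor cut out by $1-e$ is
\[
\K:=\F_4,\qquad\text{where } t=\zeta .
\]

\subsection{Cotangent bundles and contact surgery}
To make the disc cotangent bundle of $N$ into the Weinstein domain $W(N)$, one changes the canonical Liouville form near $\p N$ by an exact term and rounds the corners. Contact $(+1)$-surgery along a parametrized Legendrian sphere $K$ is the inverse of Legendrian surgery: attaching a Weinstein $n$-handle to the result gives back the original manifold, with $K$ as the boundary of the cocore \cite{ConE}. The following facts are standard; see \cite{CE} for the handle calculus.

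\begin{itemize}
\item[(W1)] Over any given compact subset of $\Int N$ we may assume that the Liouville form is canonical. So $Y(N)$ contains the cosphere bundle over that subset.
\item[(W2)] Attaching a $j$-handle to $N$ attaches a Weinstein $j$-handle to $W(N)$, away from that cosphere bundle. The domain $W(D^n)$ is the standard ball. A handle decomposition of $N$ gives a Weinstein structure, homotopic to the given one, whose skeleton is the union of the cores.
\item[(W3)] The cotangent fiber at $x\in\Int N$ is the cocore of the $n$-handle that fills in a small ball around $x$. So $(+1)$-surgery along its boundary gives $Y(N\setminus\text{ball})$.
\item[(W4)] By a \textit{standard disc} we mean the boundary-parallel Lagrangian disc bounded by the Legendrian unknot in a Darboux ball. A cotangent fiber of $W(N)$ becomes a standard disc when its base point is moved to $\p N$. Attaching a handle to a Liouville domain $W$ along the boundary of a standard disc gives $W\natural\, T^*S^n$. The disc and the core form the zero section, and the cocore is a cotangent fiber.
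\end{itemize}

If $N$ has handles of index at most $2$, then $W(N)$ is built from $Y(N)$ by attaching cells of dimension at least $2n-2$. So $Y(N)$ and $N$ have the same homology and cohomology in degrees at most $2$.

\subsection{Fillings of $Y(N)$}
We use the Eliashberg--Floer--McDuff theorem \cite{McD}: every Liouville filling of the standard contact sphere is diffeomorphic to a ball.

\begin{lemma}\label{l:filling}
Let $N$ be elementary and let $W$ be a Liouville filling of $Y(N)$. Then $H_j(Y(N);\Z)\to H_j(W;\Z)$ is an isomorphism for $j=1,2$, and $c_1(W)=0$. In particular, double covers of $Y(N)$ and classes in $H^2(Y(N);\Z)$ extend over $W$.
\end{lemma}

\begin{proof}
Attach a $2$-handle to each summand $S^1\times D^{n-1}$ and a $3$-handle to each summand $S^2\times D^{n-2}$, so that $N$ becomes a ball. The attaching spheres of the corresponding Weinstein handles form bases of the free groups $H_1(Y(N))$ and $H_2(Y(N))$. Attaching these handles to $W$ gives a Liouville filling $B$ of the standard sphere, which is acyclic. So the boundary maps $H_{j+1}(B,W)\to H_j(W)$ are isomorphisms for $j=1,2$. Hence the attaching spheres also form bases of $H_1(W)$ and $H_2(W)$. It follows that $H^1(\,\cdot\,;\Z/2)$ and $H^2(\,\cdot\,;\Z)$ restrict isomorphically to the boundary. Finally $c_1$ vanishes on $Y(N)$, because $N$ is parallelizable.
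\end{proof}

\subsection{Twisted Floer cohomology}\label{ss:floer}
Let $X$ be a Liouville domain with $c_1(X)=0$, and let $b\in H^2(X;\Z)$. We only use Lagrangian homotopy spheres and discs. They are exact and can be graded. In every Floer group, at least one of the two Lagrangians will be closed.

Choose a cocycle $B$ representing $b$ modulo $3$. On each Lagrangian $L$ choose a cochain $\theta_L$ with $\delta\theta_L=B|_L$; it is unique up to a coboundary. We count a holomorphic polygon $u$ with the weight
\[
\zeta^{\,B(u)-\theta(\p u)}\in\K .
\]
The exponent is invariant under homotopy and additive under gluing. So the usual constructions give graded groups $HF^*(L,L')$ over $\K$ with associative products; compare \cite{Rit,Sie}. We write products as compositions. We need the following properties from \cite{SeiBook}.

\begin{itemize}
\item[(F1)] The groups are invariant under graded Lagrangian isotopy, and $HF^*(L,L)\cong H^*(L;\K)$ for closed $L$. By the maximum principle \cite{AS}, the groups and products do not change when handles are attached to $X$.
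\item[(F2)] For closed $L$ there is a trace $\tr:HF^n(L,L)\to\K$. The pairing $(a',a)\mapsto\tr(a'a)$ between $HF^{n-*}(L',L)$ and $HF^*(L,L')$ is perfect. If both Lagrangians are closed, then $\tr(a'a)=\tr(aa')$.
\item[(F3)] Let $V$ be a Lagrangian sphere with graded Dehn twist $\tau$, so that $\tau V=V[1-n]$. Let $C$ meet $V$ transversely in one point, and let $p\in HF^*(V,C)$ and $q\in HF^*(C,V)$ be generators. For every closed $S$, the sequences
\begin{gather*}
HF^*(S,V)\xrightarrow{\ p\,\circ\ }HF^*(S,C)\longrightarrow HF^*(S,\tau C),\\
HF^*(V,S)\xrightarrow{\ \circ\, q\ }HF^*(C,S)\longrightarrow HF^*(\tau^{-1}C,S)
\end{gather*}
are exact in the middle, and the second map in each has degree zero.
\end{itemize}

\begin{remark}
Property (F3) is Seidel's exact triangle \cite{SeiLES}, \cite[Section 17]{SeiBook}. If $C$ is a disc, one first closes it up by attaching a handle. The weights do not affect the proof, which has three ingredients. The gluing relations respect the weights. The vanishing of the count of sections of the model Lefschetz fibration takes place near $V$, where we can take $B=0$. The final filtration argument only needs the low-energy terms to match up generators with non-zero coefficients.
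\end{remark}

\section{Conormal links and the positive Floer group}\label{s:def}

\subsection{Definition of $HF_+$}
Let $W$ be a Liouville domain with $c_1(W)=0$, and let $b\in H^2(W;\Z)$. Let $D_1,D_2\subset W$ be Lagrangian discs whose boundaries $K_1,K_2$ are disjoint parametrized spheres. Attach Weinstein handles $h_i$ along $K_i$ and put $X=W\cup h_1\cup h_2$. Then $c_1(X)=0$ and $b$ extends uniquely over $X$. The union of $D_i$ with the core of $h_i$ is a Lagrangian homotopy sphere $\overline{D}_i\subset X$.

\begin{defn}
The \textit{positive Floer group} is
\[
HF_+(D_1,D_2;b):=HF^*(\overline D_1,\overline D_2).
\]
\end{defn}

The cores are disjoint, so this group is zero whenever $D_1\cap D_2=\emptyset$.

\subsection{Reference discs}
From now on $N$, $\beta_1$ and $\beta_2$ are as in Theorem~\ref{t:invariance}, and $K_i=K(\beta_i)$. Write $\beta_i=\{r_i\leq0\}$, with $0$ a regular value of $r_i$. Choose $\delta>0$ so small that $dr_i\neq0$ where $-\delta\leq r_i\leq0$, and that $dr_1,dr_2$ are independent where both functions take values in $[-\delta,0]$.

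Let $c$ be a smooth curve in the $(r,s)$-plane which follows the axis $s=0$ for $r\leq-\delta$, continues as the graph of a positive increasing function over $(-\delta,0)$, and ends in the vertical ray $r=0$. Define
\[
L_i=\{\,s\,dr_i(x)\ :\ x\in\beta_i,\ (r_i(x),s)\in c\,\}\subset T^*N .
\]
This is a Lagrangian disc with boundary $K_i$. By the choice of $\delta$, an equation $s_1dr_1=s_2dr_2$ at a common point forces $s_1=s_2=0$. Hence
\begin{equation}\label{e:intersection}
L_1\cap L_2=R:=\{r_1\leq-\delta,\ r_2\leq-\delta\}\cong U .
\end{equation}
Near $R$, the disc $L_i$ is the graph of $df_i$, where $f_i=\rho(r_i)$. Here $\rho$ vanishes on $(-\infty,-\delta]$ and has positive derivative afterwards.

\begin{lemma}\label{l:collar}
After applying one exact symplectomorphism to both discs, $L_1$ and $L_2$ lie in the symplectization of $Y(N)$. Each of them is isotopic within the symplectization to a standard disc.
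\end{lemma}

\begin{proof}
By (W2) we may identify the completion of $W(N)$, conically at infinity, with a Weinstein manifold whose skeleton $Z$ has dimension at most $2$. The complement of $Z$ is the symplectization of $Y(N)$. Since $n+2<2n$, a generic small compactly supported Hamiltonian diffeomorphism moves $L_1\cup L_2$ off $Z$.

Shrinking $\beta_i$ to a point gives an isotopy from $L_i$ to a cotangent fiber, and (W4) continues it to a standard disc. The trace of this isotopy has dimension $n+1$. Since $n\geq4$, we have $(n+1)+2<2n$. So a generic Hamiltonian perturbation of the isotopy, with fixed ends, misses $Z$.
\end{proof}

The symplectization of $Y(N)$ embeds in the completion of each Liouville filling $W$. After enlarging $W$ by a collar, we can therefore regard $L_1$ and $L_2$ as discs in $W$.

\begin{prop}\label{p:reference}
For every Liouville filling $W$ of $Y(N)$ with $c_1(W)=0$ and every $b\in H^2(W;\Z)$,
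\[
HF_+(L_1,L_2;b)\cong H_*(U,\p_2U;\cL_b).
\]
\end{prop}

\begin{proof}
By \eqref{e:intersection}, the spheres $\overline L_1$ and $\overline L_2$ meet exactly in $R$. Near $R$, one is the graph of $dg$ over the other, where $g=f_1-f_2$. The function $g$ vanishes on $R$ and has no other critical points nearby. It increases towards $\p\beta_1$ and decreases towards $\p\beta_2$. So $R$ is an isolated invariant set of the negative gradient flow of $g$, with an index pair homotopy equivalent to $(U,\p_2U)$.

Perturb $g$ near $R$ to a Morse function. Since $R$ is connected, the action differences between the intersection points tend to zero with the perturbation. By Gromov compactness, all Floer strips then lie in any prescribed neighborhood of $R$. In particular they do not depend on $W$. On a small neighborhood of $R$ the function $g$ is $C^2$-small. For a suitable almost complex structure, the strips there correspond bijectively to gradient lines \cite{Flo,Poz}.

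It remains to identify the weights. Near $R$, the difference $\theta_{\overline L_1}-\theta_{\overline L_2}$ is a $1$-cocycle, and the weight of a thin strip is the holonomy of the associated local system along its gradient line. To evaluate this cocycle on a loop $\ell\subset R$, cap off $\ell$ by a disc in $L_1$ and by a disc in $L_2$. Stokes' theorem gives $\pm b(\sigma_\ell)$. So the Floer complex is the Morse complex of $(U,\p_2U)$ with coefficients in $\cL_b^{\pm1}$, or its dual, depending on conventions. The local systems $\cL_b$ and $\cL_b^{-1}$ are exchanged by the Frobenius automorphism of $\K$. Hence all these complexes have homology of the same dimension.
\end{proof}

\section{$HF_+$ is an invariant of the link}

The symplectic homology of a boundary connected sum is a product of two rings, and this is the source of the idempotents in \cite{McL,Zhao}. The next proposition is a Lagrangian counterpart. It needs no information about the summand $W$ beyond its first Chern class.

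\begin{prop}\label{p:rigid}
Let $W$ be a Liouville domain with $c_1(W)=0$, let $X=W\natural\,T^*S^n$, and let $b\in H^2(X;\Z)$. Let $V$ be the zero section and $C$ a cotangent fiber of the second summand. If a Lagrangian homotopy sphere $S\subset X$ meets $C$ transversely in one point, then for a suitable grading of $S$ there are
\[
u\in HF^0(V,S),\qquad v\in HF^0(S,V)
\]
with $vu=1$ and $uv=1$.
\end{prop}

\begin{proof}
\textit{Step 1: the Dehn twist $\tau$ along $V$ acts on $C$ as a non-zero shift.}
Let $\phi_s$ be the normalized geodesic flow on the complement of the zero section in $T^*S^n$. The map $\phi_\pi$ extends over the zero section as the cotangent lift of the antipodal map. We have $\tau(y)=\phi_{\chi(|y|)}(y)$, where $\chi=\pi$ near $0$ and $\chi=0$ for large arguments. The symplectomorphisms
\[
y\longmapsto\phi_{(1-s)\chi(|y|)+s\pi}(y),\qquad 0\leq s\leq1,
\]
are homogeneous at infinity. They carry $\tau C$ to the antipodal fiber, which we then rotate back to $C$. During this isotopy the boundary sweeps out a set of dimension $n<2n-1$. After a perturbation it misses the foot of the $1$-handle, so the isotopy takes place in $X$.

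Thus $\tau C$ is isotopic, as a graded Lagrangian, to $C[d]$ for some $d\in\Z$. The group $HF^*(V,C)$ is one-dimensional, and $HF^*(V,\tau C)\cong HF^*(\tau^{-1}V,C)$ is its shift by $\pm(n-1)$. Hence $d\neq0$. Applying $\tau^{-1}$ shows in the same way that $\tau^{-1}C$ is isotopic to $C[-d]$.

\textit{Step 2: the generators factor through $V$.}
Let $a\in HF^*(S,C)$ and $a'\in HF^*(C,S)$ be generators of these one-dimensional groups. By Step 1 and (F1), the group $HF^*(S,\tau C)$ is one-dimensional and lies in a degree different from that of $a$. So $a$ maps to zero in the first sequence of (F3). Therefore $a=pv$ for a homogeneous $v\in HF^*(S,V)$. Likewise the second sequence gives $a'=uq$ for a homogeneous $u\in HF^*(V,S)$.

\textit{Step 3: an idempotent.}
By (F2),
\[
0\neq\tr(a'a)=\tr(u\,qp\,v)=\tr(qp\,vu).
\]
The class $qp\in HF^*(V,V)$ has degree $n$. So $vu$ is a non-zero element of $HF^0(V,V)=\K$. After rescaling $u$ and shifting $S$, both $u$ and $v$ have degree zero and $vu=1$. Then $uv$ is an idempotent of $HF^0(S,S)=\K$. It is not zero, because $v(uv)u=1$. So $uv=1$.
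\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:invariance}]
Let $X_i=W\cup h_i$, which is a Liouville subdomain of $X=W\cup h_1\cup h_2$. By Lemma~\ref{l:collar}, $L_i$ is isotopic to a standard disc in $W$. So (W4) identifies $X_i$, up to Liouville isomorphism, with $W\natural\,T^*S^n$. Under this identification $\overline L_i$ is the zero section, and the cocore of $h_i$ is a cotangent fiber.

The sphere $\overline D_i$ meets this cocore transversely in one point, the center of the handle. By Proposition~\ref{p:rigid}, $\overline D_i$ and $\overline L_i$ are isomorphic in $X_i$. By (F1) they remain isomorphic in $X$. Composing with the two isomorphisms gives
\[
HF^*(\overline D_1,\overline D_2)\cong HF^*(\overline L_1,\overline L_2),
\]
and Proposition~\ref{p:reference} computes the right-hand side.
\end{proof}

\section{A link built from the trefoil}\label{s:trefoil}

Say that two balls have a \textit{co-oriented tangency} at a common boundary point if their outward conormals agree there. An isotopy of pairs of balls without co-oriented tangencies induces a Legendrian isotopy of the conormal link. Tangencies with opposite conormals are allowed.

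\subsection{Two balls in dimension three}
Let $B_r\subset\R^3$ be the closed ball of radius $r$. Take an embedded arc which starts on $\p B_2$, runs radially to $\p B_1$, crosses $B_1$ as a trefoil-knotted arc, leaves $B_1$ radially, and ends at a point $o$ with $|o|=3/2$. Let $F$ be a thin neighborhood of this arc with a round tip. We call it the \textit{finger}. Put
\[
\alpha_1=B_1,\qquad\alpha_2=\overline{B_2\setminus F},
\]
with corners rounded. Retracting the finger shows that $\alpha_2$ is a ball. Both balls lie in the interior of
\[
P=B_3\setminus\{\text{a small open ball around }o\}\cong S^2\times[0,1].
\]
Their boundaries are transverse. The intersection $E=\alpha_1\cap\alpha_2$ is the exterior of the trefoil, and $A=E\cap\p\alpha_2$ is a meridional annulus.

Let $\ell$ be a meridian near the point where the finger leaves $B_1$. It bounds a disc across the finger in $\alpha_1$, and a cap around the tip in $\alpha_2$. These two discs enclose $o$. So $\sigma_\ell$ generates $H_2(P)$.

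\begin{lemma}\label{l:alexander}
If $b\in H^2(P;\Z)$ is a generator, then $H_*(E,A;\cL_b)\neq0$.
\end{lemma}

\begin{proof}
The pair $(E,A)$ is homotopy equivalent to the pair formed by the presentation complex of $\langle x,y\mid xyx=yxy\rangle$ and its circle $x$. The relative complex has one $1$-cell and one $2$-cell. With both meridians $x,y$ acting by $t$, the differential is the Fox derivative with respect to $y$, which is $t-1-t^2$. Over $\F_2[\Z/3]$ this is the idempotent $e$. It vanishes in $\K$ for $t=\zeta^{\pm1}$, so the homology is two-dimensional.
\end{proof}

\begin{lemma}\label{l:unlink}
In $B_3$, the pair $(\alpha_1,\alpha_2)$ is isotopic, without co-oriented tangencies, to a pair of disjoint balls.
\end{lemma}

\begin{proof}
First keep $\alpha_1$ fixed and retract the finger along the arc. Stop when it is a straight radial finger whose tip reaches a little way into $B_1$. The only tangency occurs when the tip passes the point where the arc leaves $B_1$. There the outward conormal of $\alpha_1$ points forwards along the arc. The outward conormal of $\alpha_2$ points into the finger, that is, backwards. So the tangency is not co-oriented.

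Now the finger is convex. Choose a point $z$ in the interior of $F\cap B_1$, and shrink $\alpha_1$ homothetically towards $z$ until it lies inside $F$. A co-oriented tangency would be a point at which the convex bodies $\alpha_1$ and $F$ have opposite outward conormals. They would then be separated by a plane. This is impossible, since both contain $z$ in their interiors.
\end{proof}

\subsection{Thickening}
Write $\alpha_i=\{a_i\leq0\}$, where $a_i\geq-1$ and $0$ is a regular value. Let $D\subset\R^{n-3}$ be the disc of radius $4$. Let $\kappa:D\to[0,\infty)$ be a radial function which vanishes for $|w|\leq2$, has positive radial derivative for $|w|>2$, and exceeds $1$ on $\p D$. In $P\times D\cong S^2\times D^{n-2}$ define the balls
\[
\beta_1=\{a_1(x)+|w|^2\leq0\},\qquad\beta_2=\{a_2(x)+\kappa(w)\leq0\}.
\]

\begin{prop}\label{p:model}
The balls $\beta_1,\beta_2$ have transverse boundaries and connected intersection $U$. If $b$ generates $H^2(P\times D;\Z)$, then $H_*(U,\p_2U;\cL_b)\neq0$. In $B_3\times D$, the pair is isotopic without co-oriented tangencies to a pair of disjoint balls.
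\end{prop}

\begin{proof}
On $\beta_1$ we have $|w|\leq1$, so $\kappa$ and $d\kappa$ vanish there. At a common boundary point, the two conormals are therefore $da_1+2w\cdot dw$ and $da_2$. They can be proportional only if $w=0$, and then $\alpha_1$ and $\alpha_2$ are tangent with the same factor of proportionality. This proves transversality. Applied to defining functions for the isotopy of Lemma~\ref{l:unlink}, it also proves the last claim.

Finally, $U=\{a_2\leq0,\ a_1+|w|^2\leq0\}$. Scaling $w$ to $0$ retracts $(U,\p_2U)$ onto $(E,A)$. So the remaining claims follow from Lemma~\ref{l:alexander}.
\end{proof}

\section{Erasing the invariant with one handle}\label{s:handle}

Two disjoint balls can be shrunk to two points, and their conormals then become cosphere fibers with the standard parametrizations. By Proposition~\ref{p:model}, condition (1) of Theorem~\ref{t:technical} therefore holds for any embedding of $P\times D$ into $N$ which extends to an embedding of $B_3\times D$ into $N'$.

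\begin{proof}[Proof of Theorem~\ref{t:technical}]
\textit{The case $k=3$.} Take $N=\wt N=P\times D$ and $N'=B_3\times D$. Then $N'$ is obtained from $N$ by attaching a $3$-handle, and all claims are contained in Proposition~\ref{p:model}.

\textit{The case $k=2$.} Let $N'=S^2\times D^{n-2}$. Let $N$ be the complement of a neighborhood of a small boundary-parallel $(n-2)$-disc $\Gamma\subset N'$. Then
\[
N\cong(S^2\times D^{n-2})\,\natural\,(S^1\times D^{n-1}),
\]
and $N'$ is obtained from $N$ by attaching a $2$-handle with cocore $\Gamma$. The connected double cover $\wt N$ is elementary. Its second homology has as a basis the two lifts $S_0,S_1$ of the sphere $S^2\times\{0\}$.

Choose a short segment $I\subset D^{n-2}$ through the origin, so that $S^2\times I$ misses $\Gamma$. Let $S^\pm$ be the two components of $S^2\times\p I$, and let $\gamma_0=\{x\}\times I$ for some $x\in S^2$. Removing from $S^2\times I$ a thin open tube around $\gamma_0$ leaves a $3$-ball. Its boundary consists of $S^+$ and $S^-$, joined by a tube along $\gamma_0$.

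Isotope $\gamma_0$ in $N'$ by a finger move which crosses $\Gamma$ once, keeping its ends fixed and its interior away from $S^\pm$. Call the resulting arc $\gamma$. It lies in $N$, and the loop formed by $\gamma$ and $\gamma_0$ generates $\pi_1(N)$. Extend the finger move to an isotopy of $N'$ fixing $S^\pm$. If the tube is thin enough, this isotopy carries the $3$-ball to a $3$-ball $Q\subset N'$ whose boundary $\sigma$ lies in $\Int N$. The sphere $\sigma$ consists of $S^+$ and $S^-$, with opposite orientations, joined by a tube along $\gamma$. Since $\gamma$ passes from one sheet of $\wt N$ to the other, a lift of $\sigma$ represents $\pm(S_0-S_1)$.

Identify a tubular neighborhood of $Q$ with $B_3\times D$, in such a way that $P\times D$ is a thin neighborhood of $\sigma$ contained in $\Int N$. Transport $\beta_1$ and $\beta_2$ by this identification. Then (1) holds. The manifold $P\times D$ is simply connected, so it lifts to $\wt N$, which gives (2). Finally, take $b\in H^2(\wt N;\Z)$ with $b(S_0)=1$ and $b(S_1)=0$. It restricts to a generator on the lift of $P\times D$. So (3) follows from Proposition~\ref{p:model}.
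\end{proof}

\end{document}
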